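\documentclass{article}
\title{Prime ideals of $p$-adic distribution algebras and Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\theoremstyle{plain}
\newtheorem{mythm}[mydef]{Theorem}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{mycor}[mydef]{Corollary}
\newtheorem{myprop}[mydef]{Proposition}
\newtheorem{Theorem}{Theorem}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bg}{\bar{\mathfrak{g}}}
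\newcommand{\bh}{\bar{\mathfrak{h}}}
\newcommand{\Uh}{\widehat{U}}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a control theorem for the closed prime ideals of the locally analytic distribution algebra $D(G,K)$, and for the prime ideals of the Iwasawa algebra $KG$, of an arbitrary compact $p$-adic Lie group $G$. We deduce that every prime ideal of $KG$ is the annihilator of a module induced from a finite-dimensional representation of a subgroup with open normaliser. When the Lie algebra is simple, we also prove Duflo's theorem for $D(G,K)$ and determine the annihilators of irreducible admissible locally analytic representations.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

Let $G$ be a compact $p$-adic Lie group with $\Qp$-Lie algebra $\g$, and let $K$ be a finite extension of $\Qp$. Admissible Banach representations of $G$ are governed by the Iwasawa algebra $KG$ \cite{ST1}, and admissible locally analytic representations by the distribution algebra $D(G,K)$ \cite{ST2}. As with enveloping algebras, one does not expect to list the simple modules. One asks instead for their annihilators, and more generally for the prime ideals. For Iwasawa algebras this problem is surveyed in \cite{AB}.

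The known results on $KG$ concern two extreme cases. For split simple $\g$, Ardakov and Wadsley \cite{AW2} proved that affinoid Verma modules are faithful, and reduced the problem to two questions. Their Question A, on primitive ideals of affinoid enveloping algebras, was answered by Stanciu \cite{Stanciu}. Their Question B asks whether all infinite-dimensional affinoid highest-weight modules are faithful over $KG$. Mann answered it for generalised Verma modules and for $\mathfrak{sl}_3$ in \cite{Mann1}, and later in types A and D (see \cite{Mann2} and the references there). For nilpotent $G$, Jones \cite{Jones} described the primitive ideals, and Jones and Woods \cite{JW} have described all primes for several families of groups. Neither set of methods covers a general group. For $D(G,K)$ we know of no earlier classification in the non-abelian case.

Our first result has no hypothesis on $G$ or on $p$.

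\begin{Theorem}\label{thm1}
Let $G$ be a compact $p$-adic Lie group and $P$ a prime ideal of $KG$. Then there are a closed subgroup $H$ with open normaliser, a complete discretely valued extension $L$ of $K$, and an absolutely irreducible finite-dimensional continuous representation $V$ of $H$ over $L$, such that
$$P=\Ann_{KG}(KG\otimes_{KH}V).$$
If $G$ is uniform, $H$ can be taken to be normal. If $P$ is primitive and $\g$ is the Lie algebra of a linear algebraic group, $L$ can be taken to be finite over $K$.
\end{Theorem}

\noindent This is an analogue of Roseblade's theory for polycyclic groups \cite{Roseblade}. For simple $\g$ the subgroup $H$ is either open or finite, and this dichotomy contains Question B over our coefficient fields (Corollary \ref{special}).

The algebra $D(G,K)$ contains $U(\g_K)$ and has many more primes than $KG$. For simple $\g$ we can say exactly what they are, given an infinitesimal character.

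\begin{Theorem}\label{thm2}
Suppose that $\g$ is simple, that $\Ad(G)$ lies in the identity component of the algebraic group $\Aut(\g)$, and that $G$ has no non-trivial finite normal subgroup. (The last two conditions hold if $G$ is uniform.) Then $I\mapsto D(G,K)I$ is a bijection from
\begin{itemize}
\item the primitive ideals of infinite codimension in $U(\g_K)$, to
\item the closed prime ideals of infinite codimension in $D(G,K)$ which contain an ideal of finite codimension of the centre of $U(\g_K)$.
\end{itemize}
Moreover, $D(G,K)I$ is the only closed two-sided ideal whose intersection with $U(\g_K)$ is $I$.
\end{Theorem}

\noindent By Duflo's theorem \cite{Duflo}, the ideals $I$ are annihilators of simple highest-weight modules, after a finite extension of scalars. Theorem \ref{thm2} also applies to representations of non-compact groups such as $GL_n(F)$.

\begin{Theorem}\label{thm3}
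Let $F/\Qp$ be finite, and let $\mathbf{G}$ be a connected reductive $F$-group with almost $F$-simple derived group. Let $G$ be a compact open subgroup of $\mathbf{G}^{\mathrm{der}}(F)$ meeting the centre trivially. Let $V$ be a topologically irreducible admissible locally $\Qp$-analytic representation of $\mathbf{G}(F)$ over $K$. Then $I=\Ann_{U(\g_K)}V$ is primitive. Either $I$ has finite codimension, or
$$\Ann_{D(G,K)}V=D(G,K)I.$$
\end{Theorem}

\noindent In the second case, every relation satisfied by the distributions on $G$ acting on $V$ is a consequence of relations in the Lie algebra.

We do not treat primes in characteristic $p$. Nor do we decide, for general $G$, which pairs $(H,V)$ in Theorem \ref{thm1} give prime ideals, or when two pairs give the same one.

\subsection{Set-up}

Write $\cO$ for the ring of integers of $K$ and normalise $|p|=p^{-1}$. Put $\cO G=\cO[[G]]$, $KG=K\otimes_{\cO}\cO G$, $D(G)=D(G,K)$ and $U=U(\g_K)$. Analytic means $\Qp$-analytic. Ideals are two-sided unless stated otherwise, and Noetherian means Noetherian on both sides.

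Let $A(G)$ denote either $KG$ or $D(G)$. We write $f\cdot\lambda$ for the product of a distribution $\lambda\in A(G)$ by a locally constant function $f$.

\begin{mydef}
An ideal $P$ of $A(G)$ is \emph{controlled} by a closed normal subgroup $H$ if $f\cdot P\subseteq P$ for every locally constant function $f$ on $G/H$. If $G'\leq G$ is open and $P'$ is an ideal of $A(G')$, we put
$$\Ind_{G'}^GP'=\{\lambda\in A(G)\mid 1_{G'}\cdot(g\lambda h)\in P'\text{ for all }g,h\in G\}.$$
This is the annihilator of $A(G)\otimes_{A(G')}(A(G')/P')$.
\end{mydef}

\noindent For $KG$, control implies $P=KG(P\cap KH)$, as in \cite{controller}; see Lemma \ref{generated}.

We call $\g$ \emph{splittable} if it is spanned by its nilradical (the largest nilpotent ideal) and its $\ad$-semisimple elements. By the Levi decomposition, the Lie algebra of any linear algebraic group is splittable. So is any nilpotent Lie algebra.

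All three theorems above come from the following one.

\begin{mythm}\label{main}
Let $P$ be a prime ideal of $A(G)$, closed if $A(G)=D(G)$. Then $P=\Ind_{G'}^GP'$, where $G'$ is an open subgroup and $P'$ is a prime ideal of $A(G')$ controlled by a closed normal subgroup $H$ of $G'$ with the following properties. Let $\bar G$ and $\bar H$ be the images of $G'$ and $H$ in $A(G')/P'$, with Lie algebras $\bg$ and $\bh$. Then $\bh=\fs\oplus\fa$ for ideals $\fs$ and $\fa$ of $\bg$ such that:
\begin{enumerate}
\item $\fs$ is semisimple, and every closed subgroup of $\bar G$ with Lie algebra $\fs$ spans a finite-dimensional subalgebra of $A(G')/P'$;
\item $\fa$ lies in the centre of the nilradical of $\bg$;
\item if $\g$ is splittable, then $\fa$ is central in $\bg$.
\end{enumerate}
\end{mythm}

\noindent The proof uses no highest-weight theory, and runs as follows.

\begin{itemize}
\item In \S\ref{reduction} we realise $P$ as the kernel of a map to one prime Noetherian Banach algebra $R$. Passing to Banach completions is a method of \cite{AW1}. We then arrange that the closure of the image of $U$ is also prime, following the pattern of \cite{LP}.

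\item In \S\ref{xinner} we keep $R$ fixed and consider a decreasing sequence of dense subrings $B_m$ of this closure, the images of the affinoid enveloping algebras. An argument from the theory of crossed products \cite{FM,LP} shows that $P'$ is controlled by the group $H$ of elements which are X-inner on every $B_m$.

\item The new point is Proposition \ref{nilprop}. An $\ad$-nilpotent element $X$ acts on the elements of $B_m$ with a rate of decay that improves without bound as $m$ grows. In a fixed Noetherian Banach algebra, only a nilpotent element can have powers that decay arbitrarily fast. Comparing the two severely restricts how $H$ can move $X$.

\item In \S\ref{proofsection} these restrictions determine the structure of $\bh$. We prove Theorems \ref{thm2} and \ref{thm3} in \S\ref{simplesection}, and Theorem \ref{thm1} in \S\ref{application}.
\end{itemize}

\section{Background}

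\subsection{Noetherian Banach algebras}

Norms on algebras are non-archimedean and submultiplicative. Over a Noetherian Banach algebra, a finitely generated module has a unique Banach module topology, its submodules are closed, and homomorphisms between such modules are continuous \cite[Proposition 2.1]{ST2}. By the open mapping theorem, an injective homomorphism is bounded below. We will also use that a dense subring of a prime Banach algebra is prime.

\begin{mylem}\label{banach}
Let $R$ be a Noetherian Banach algebra.
\begin{enumerate}
\item For $y\in R$ there are $l\geq0$ and $\eta>0$ such that $\|vy\|\geq\eta\|v\|$ for all $v\in Ry^l$. If $y$ has zero left annihilator, we can take $l=0$.
\item If a subset $S\subseteq R$ has zero left annihilator, there are $s_1,\dots,s_k\in S$ and $C>0$ such that $\|v\|\leq C\max_i\|vs_i\|$ for all $v\in R$.
\end{enumerate}
\end{mylem}

\begin{proof}
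For (1), choose $l$ at which the left annihilators of the powers of $y$ stabilise. Right multiplication by $y$ is then an injective endomorphism of the left module $Ry^l$. For (2), choose $s_i\in S$ generating the right ideal $SR$. Then $v\mapsto(vs_i)_i$ is an injective homomorphism $R\to R^k$.
\end{proof}

\subsection{Distribution algebras}

We recall the following from \cite[\S3, Theorems 5.1 and 5.2]{ST2}. We have $D(G)=\varprojlim_rD_r$, where the $D_r$ are Noetherian Banach algebras. The transition maps and the maps $D(G)\to D_r$ are flat, and $K[G]$ is dense in $D(G)$ and in each $D_r$. Finitely generated left ideals are closed. For a closed left ideal $J$ we have $J=\varprojlim D_rJ$ and $D(G)/J=\varprojlim D_r/D_rJ$. If $(N_r)$ is a system of finitely generated $D_r$-modules compatible with base change, then $N_r=D_r\otimes_{D(G)}\varprojlim N_{r'}$. Finally, $KG$ is Noetherian and $KG\to D(G)$ is faithfully flat.

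We also need Frommer's theorem \cite[Theorem 1.4.2]{Kohlhaase}: the closure of $U$ in $D_r$ is Noetherian, and $D_r$ is a finitely generated module over it.

\begin{mylem}\label{fromDr}
Let $P$ be a prime ideal of $A(G)$, closed if $A(G)=D(G)$. Then $P$ is the preimage of a prime ideal of some $D_r$.
\end{mylem}

\begin{proof}
The left ideal $P_r=D_rP$ is closed, so it is two-sided by density. By the facts above we can fix $r$ with $P_r\neq D_r$. Let $Q/P_r$ be maximal among the right annihilators of non-zero ideals of $D_r/P_r$. Then $Q$ is prime. Its preimage $I\supseteq P$ in $A(G)$ has non-zero left annihilator in $D_r/P_r$. Suppose that $I\neq P$, so that $I$ has zero left annihilator in $A(G)/P$.

If $A(G)=KG$, choose generators $a_1,\dots,a_k$ of $I$ as a right ideal. The map $v\mapsto(va_i)_i$ is injective on $KG/P$. By flatness it is injective on $D_r/P_r$, a contradiction.

If $A(G)=D(G)$, let $N_{r'}$ be the left annihilator of $I$ in $D_{r'}/P_{r'}$, for each $r'$. Choose $a_1,\dots,a_k\in I$ generating the right ideal $ID_{r'}$. For every $r''\leq r'$, the module $N_{r''}$ is the kernel of $v\mapsto(va_i)_i$. So by flatness the system $(N_{r'})$ is compatible with base change. Its inverse limit is the left annihilator of $I$ in $D(G)/P$, which is zero. Hence $N_r=0$, again a contradiction.
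\end{proof}

\subsection{Affinoid enveloping algebras}\label{affinoid}

Fix an open normal uniform subgroup $G_0$ of $G$, and put $G_m=G_0^{p^m}$. Let $x_1,\dots,x_d$ be a basis of the Lie lattice $\mathcal{L}=\log G_0\subseteq\g$. For $m\geq0$, let $\Uh_m$ be the completion of $U$ for the norm
$$\Big\|\sum c_\alpha x^\alpha\Big\|_m=\max|c_\alpha|p^{m|\alpha|},$$
whose unit ball is $U(p^m\mathcal{L}_{\cO})$. This is a Noetherian Banach algebra, and $\Uh_{m+1}\subseteq\Uh_m$. The group $G$ acts on it isometrically. For $x\in\mathcal{L}$, the derivation $\ad x$ has norm at most $1$ on every $\Uh_m$.

If $y_1,\dots,y_d$ is any basis of $\g_K$ whose $\cO$-span contains $\mathcal{L}$, then $\sum\cO p^my_i$ is a Lie lattice for large $m$. For such $m$, every $u\in\Uh_m$ has an expansion
\begin{equation}\label{otherbasis}
u=\sum c_\alpha y^\alpha\quad\text{with}\quad|c_\alpha|\leq\|u\|_m\,p^{-m|\alpha|}.
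\end{equation}

Use the coordinates $t\mapsto\prod_i\exp(p^{m+2}t_ix_i)$, $t\in\Zp^d$, on $G_{m+2}$. The monomials $t^\alpha$ form a bounded set of locally analytic functions. Therefore
$$\iota(\lambda)=\sum_\alpha\lambda(t^\alpha)\,p^{(m+2)|\alpha|}x^\alpha/\alpha!$$
defines a continuous map $\iota:D(G_{m+2})\to\Uh_m$. It sends a group element $\exp x$ to the exponential series of $x$. So it is an algebra homomorphism, and it is the identity on $U$.

Let $\tau:D(G)\to R$ be a continuous homomorphism to a Banach algebra. Near $0$, a continuous one-parameter subgroup of $R^\times$ is the exponential of its derivative. So we can choose $m_0$ such that $\|\tau(x_i)\|\leq p^{m_0}$ for all $i$, and $\tau(\exp x)=\exp\tau(x)$ for $x\in p^{m_0+2}\mathcal{L}$. For $m\geq m_0$, the map $\tau|_U$ extends continuously to $\Uh_m$, and we denote the extension by $\tau$ too. By density of the group elements, $\tau\circ\iota=\tau$ on $D(G_{m+2})$. We write ${}^gb=\tau(g)b\tau(g)^{-1}$ for $g\in G$ and $b\in R$.

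\section{Reduction to tight models}\label{reduction}

\begin{mydef}
A \emph{model} of $G$ is a continuous homomorphism $\tau:D(G)\to R$ to a prime Banach algebra, such that the closure $R_0$ of $\tau(U)$ is Noetherian and $R=\sum_{g\in G}R_0\tau(g)$. It is \emph{tight} if $R_0$ is prime.
\end{mydef}

\noindent In a model, $\tau(G)$ normalises $R_0$ and $\tau(G_m)\subseteq R_0$ for large $m$. So $R$ is a finitely generated $R_0$-module on either side, and is Noetherian. Also $\tau(K[G])$ is dense in $R$. If $I$ is a $G$-stable ideal of $R_0$, then $IR=RI$ is an ideal of $R$.

If $Q$ is a prime ideal of $D_r$, then $D(G)\to D_r/Q$ is a model. This follows from Frommer's theorem, because submodules of finitely generated modules are closed.

\begin{myprop}\label{tight}
For every model $\tau$ of $G$ there are an open subgroup $G'$ and a tight model $\tau'$ of $G'$ such that $\ker\tau=\Ind_{G'}^G\ker\tau'$.
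\end{myprop}

\begin{proof}
Since $R$ is prime, a product of two non-zero $G$-stable ideals of $R_0$ is non-zero. So $R_0$ is semiprime, and its minimal primes form one $G$-orbit. Let $\mathfrak{q}$ be one of them and $G'$ its stabiliser, which is open. Let $\fb$ be the intersection of the others, with $\fb=R_0$ if there are none. Then $\fb\neq0$ and $\fb\cap\mathfrak{q}=0$. For $g\notin G'$ we have ${}^g\fb\subseteq\mathfrak{q}$, so $\fb\tau(g)\fb=0$.

Put $S=\sum_{g\in G'}R_0\tau(g)$. This is a closed subalgebra of $R$ containing $\tau(D(G'))$. It satisfies $\fb S=S\fb$ and $\fb R\fb=\fb S\fb$. Hence $T=\{x\in S\mid\fb x\fb=0\}$ is an ideal of $S$, and $T\cap R_0=\mathfrak{q}$. If $x,y\in S\setminus T$, then
$$0\neq(\fb x\fb)R(\fb y\fb)\subseteq\fb xSy\fb,$$
so $T$ is prime. The image $R_0/\mathfrak{q}$ of $R_0$ is closed in $S/T$. Thus the induced map $\tau':D(G')\to S/T$ is a tight model.

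By primeness and density, $\tau(\lambda)=0$ if and only if $\fb\tau(g\lambda h)\fb=0$ for all $g,h\in G$. Since $\fb\tau(\mu)\fb=\fb\tau(1_{G'}\cdot\mu)\fb$ for all $\mu\in D(G)$, the result follows.
\end{proof}

\section{X-inner automorphisms}\label{xinner}

\subsection{Set-up}

\textbf{In this section $\tau:D(G)\to R$ is a tight model. We assume that $K$ is \emph{large}, meaning that every polynomial over $\Qp$ of degree at most $\dim\g$ splits in $K$.} Such finite extensions exist, as $\Qp$ has only finitely many extensions of each degree.

Let $\bg=\tau(\g)$, a $\Qp$-Lie algebra inside $R_0$, and let $\n$ be its nilradical. For $m\geq m_0$ put $B_m=\tau(\Uh_m)$. This is a $G$-stable dense subring of $R_0$, so it is prime. It carries two norms: the norm $\|\cdot\|$ of $R$, and the quotient norm $\|\cdot\|_m$, for which it is a Noetherian Banach algebra.

\begin{mylem}\label{torsionfree}
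A non-zero ideal $I$ of $B_m$ has zero left and right annihilators in $R$.
\end{mylem}

\begin{proof}
As $\tau(G_{m+2})\subseteq B_m$, the ideal $I$ has finitely many $G$-conjugates. Their intersection is non-zero because $B_m$ is prime. Its closure $I'$ is a $G$-stable ideal of $R_0$, so $I'R=RI'$ is a non-zero ideal of the prime ring $R$.
\end{proof}

\begin{mylem}\label{regular}
Every non-zero $X\in K\n$ has zero left annihilator in $R_0$.
\end{mylem}

\begin{proof}
The ring $\tau(U)$ is a prime quotient of the enveloping algebra of $K\bg$. In characteristic zero, a prime ideal meets the enveloping algebra of a Lie ideal in a prime ideal \cite[3.3.4]{Dixmier}, and primes of the enveloping algebra of a nilpotent Lie algebra are completely prime \cite[3.7.2]{Dixmier}. So $K\n$ generates a domain, and $X$ is not nilpotent.

The left annihilators in $R_0$ of the powers of $X$ stabilise, say at the left annihilator $T$ of $X^l$. Since $\ad X$ is locally nilpotent on $\tau(U)$, for each $u\in\tau(U)$ we have $uX^k\in X^lR_0$ for large $k$. Hence $Tu\subseteq T$, and by density $T$ is an ideal. As $TX^l=0$ and $R_0$ is prime, $T=0$.
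\end{proof}

\begin{mydef}
An element $g\in G$ is \emph{X-inner at level $m$} if there are a non-zero ideal $I$ of $B_m$ and a non-zero additive map $\phi:I\to B_m$ such that
$$\phi(aub)=a\,\phi(u)\,{}^gb\qquad(a,b\in B_m,\ u\in I).$$
Let $N_m$ be the set of such $g$, and put $H=\bigcap_{m\geq m_0}N_m$.
\end{mydef}

\begin{mylem}\label{phibounded}
Such a map $\phi$ is injective, its image is an ideal, and it is bounded for each of the norms $\|\cdot\|_m$ and $\|\cdot\|$.
\end{mylem}

\begin{proof}
The image is clearly an ideal. For $u,w\in I$, expanding $\phi(uw)$ in two ways gives
$$\phi(u)\,{}^gw=u\,\phi(w).$$
If $\phi(u)=0$, then $u\phi(I)=0$, so $u=0$. The map is bounded for $\|\cdot\|_m$ because it is a homomorphism of finitely generated left modules. By Lemmas \ref{torsionfree} and \ref{banach}(2), there are $w_1,\dots,w_k\in I$ and $C$ such that
$$\|\phi(u)\|\leq C\max_i\|\phi(u)\,{}^gw_i\|\leq C\max_i\|\phi(w_i)\|\,\|u\|.\qedhere$$
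\end{proof}

\subsection{The controlling subgroup}

The next proof is the usual minimal relation argument for crossed products \cite{FM,LP}.

\begin{myprop}\label{control}
Each $N_m$ is an open normal subgroup of $G$, and $\ker\tau$ is controlled by $H$.
\end{myprop}

\begin{proof}
The maps $\phi$ can be inverted and conjugated by $G$. They can also be composed, after shrinking their domains, since two non-zero ideals of $B_m$ intersect non-trivially. So $N_m$ is a normal subgroup. It contains $G_{m+2}$, as we see by taking $\phi(u)=u\tau(g)^{-1}$. By compactness, a locally constant function on $G/H$ factors through $G/(N_{m_0}\cap\dots\cap N_m)$ for some $m$. It is therefore enough to show that each $N_m$ controls $\ker\tau$.

Let $T$ be a transversal to $G_{m+2}$ in $G$. Call $b=(b_t)\in B_m^T$ a \emph{relation} if $\sum b_t\tau(t)=0$. Say that it \emph{splits} if the partial sum over each coset of $N_m$ is zero. Since $\tau(D(G_{m+2}))\subseteq B_m$, it suffices to show that every relation splits. The relations form a $B_m$-bimodule under $a(b_t)a'=(ab_t\,{}^ta')$.

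Suppose $b$ is a non-split relation with minimal support. Let $S$ be minimal among the supports of non-zero relations that are contained in the support of $b$, and fix $s\in S$. On the relations $c$ supported in $S$, the map $c\mapsto c_s$ is injective, and its image is a non-zero ideal $I$. For $s'\in S$, the map $c_s\mapsto c_{s'}$ shows that $s's^{-1}\in N_m$. So all these relations $c$ split.

Given $u\in I$, choose such a $c$ with $c_s=ub_s$. Then $ub-c$ has smaller support than $b$, so it splits, and hence so does $ub$. Thus $I$ kills each partial sum of $b$. By Lemma \ref{torsionfree} these sums vanish, a contradiction.
\end{proof}

\subsection{The action on $\ad$-nilpotent elements}

\begin{myprop}\label{nilprop}
Let $g\in H$. Suppose that $X\in K\bg$ is $\ad$-nilpotent on $K\bg$ and commutes with ${}^gX$. Then $Y={}^gX-X$ is a nilpotent element of $R$.
\end{myprop}

\begin{proof}
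Define operators on $R$ by
$$\delta(v)=Xv-vX,\qquad\delta'(v)=Xv-v\,{}^gX.$$
They commute, and $\delta-\delta'$ is right multiplication by $Y$. Choose $c\geq1$ bounding their norms, and $n\geq1$ with $\delta^{n+1}(\bg)=0$. Let $l$ and $\eta$ be given by Lemma \ref{banach}(1) for $Y\in R$. None of these constants depends on $m$, so we can fix $m$ with
$$\epsilon:=c\,p^{-(m-m_0)/n}\leq1\quad\text{and}\quad(c\epsilon)^{1/2}<\eta.$$

Any $u\in B_m$ is a sum $\sum_ju_j$, where $u_j$ is a linear combination of products of $j$ elements of $\bg$ and $\|u_j\|=O(p^{-(m-m_0)j})$. By the Leibniz rule, $\delta^ku_j=0$ when $k>nj$. Therefore
\begin{equation}\label{decay}
\|\delta^ku\|=O(\epsilon^k)\qquad(u\in B_m).
\end{equation}

Let $\phi:I\to B_m$ show that $g\in N_m$. Take $u\in I$ and put $w=\phi(u)$. Since $X\in B_m$, we have $\phi\delta=\delta'\phi$ on $I$. So \eqref{decay} for $u$, together with Lemma \ref{phibounded}, gives $\|\delta'^kw\|=O(\epsilon^k)$. On the other hand, \eqref{decay} for $w$ gives $\|\delta^kw\|=O(\epsilon^k)$.

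In each term $\delta^i\delta'^{k-i}w$, one of the two exponents is at least $k/2$. Applying that operator first bounds the term by $O((c\epsilon)^{k/2})$, uniformly in $i$. By the binomial theorem,
$$\|wY^k\|=\|(\delta-\delta')^kw\|=O((c\epsilon)^{k/2}).$$
But $\|wY^{l+k}\|\geq\eta^k\|wY^l\|$ for all $k$, so $wY^l=0$. Thus $\phi(I)Y^l=0$, and $Y^l=0$ by Lemma \ref{torsionfree}.
\end{proof}

Let $\h$ be the Lie algebra of $H$, and put $\bh=\tau(\h)$. This is an ideal of $\bg$. If $Z\in\bh$ and $k$ is large, then some element of $H$ acts on $K\bg$ as $\exp(p^k\ad Z)$.

\begin{mycor}\label{twocases}
Let $Z\in\bh$ and $X\in K\bg$.
\begin{enumerate}
\item If $[Z,X]=aX$ with $a\in K^\times$, then $X$ is nilpotent in $R$.
\item If $X$ is $\ad$-nilpotent and $Y=[Z,X]$ commutes with both $X$ and $Z$, then $Y$ is nilpotent in $R$.
\end{enumerate}
\end{mycor}

\begin{proof}
Let $g\in H$ act as $\exp(p^k\ad Z)$. In (1), $\ad X$ shifts the generalised eigenspaces of $\ad Z$ by $a$, so it is nilpotent, and ${}^gX-X=(\exp(p^ka)-1)X$. In (2), ${}^gX-X=p^kY$. Now apply Proposition \ref{nilprop}.
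\end{proof}

\subsection{The action on $\ad$-semisimple elements}

The following result is needed only for part (3) of Theorem \ref{main}.

\begin{myprop}\label{ssprop}
Let $\fa\subseteq\bh$ be an abelian ideal of $\bg$, and let $t\in\g$ be $\ad$-semisimple. Then $[\tau(t),\fa]=0$.
\end{myprop}

\begin{proof}
Write $\delta=\ad\tau(t)$, and suppose that $Y=\delta(Z)\neq0$ for some $Z\in\fa$. After scaling $Z$, some $g\in H$ acts as $\exp(\ad Z)$, so that ${}^g\tau(t)=\tau(t)-Y$. Put $\delta'(v)=\delta(v)+vY$. Any map $\phi$ attached to $g$ then satisfies $\phi\delta=\delta'\phi$. Choose $c$ bounding the norm of $\delta$ on $R$ and the norm of $\ad t$ on every $\Uh_m$.

As $K$ is large, $\ad t$ is diagonalisable on $\g_K$. Its eigenvalues generate a free abelian subgroup $\Omega$ of $K$ with compact closure. Write $Y=\sum Y_\mu$ with $Y_\mu\in K\fa$ of eigenvalue $\mu$, and note that $Y_0=0$. Choose a homomorphism $\nu:\Omega\to\mathbb{Z}$ whose maximum on $\{\mu\mid Y_\mu\neq0\}$ is positive and is attained at a single point $\mu_0$. Since $\fa\subseteq\n$, Lemmas \ref{regular} and \ref{banach}(1) give $\eta>0$ with $\|vY_{\mu_0}\|\geq\eta\|v\|$ for all $v\in R_0$. Fix $s>1$ so large that
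$$\theta:=\eta s^{\nu(\mu_0)}>c\quad\text{and}\quad\theta>s^{\nu(\mu)}\|Y_\mu\|\text{ for all }\mu\neq\mu_0.$$

Now apply \eqref{otherbasis} with a basis of eigenvectors. For $m$ large, every $u\in B_m$ is a convergent sum $\sum_{\mu\in\Omega}u_\mu$ in $R_0$ with $\delta u_\mu=\mu u_\mu$, and
$$|u|:=\sup_\mu s^{\nu(\mu)}\|u_\mu\|=O(\|u\|_m).$$
This expansion is unique. Indeed, suppose $\sum u_\mu=0$. Then $\sum f(\mu)u_\mu=0$ for every polynomial $f$. By the $p$-adic Weierstrass theorem, the same holds for every continuous function $f$ on $\bar\Omega$. Taking for $f$ the characteristic functions of shrinking balls around $\mu$ gives $u_\mu=0$. So $|\cdot|$ is a well-defined norm on $B_m$.

By the choice of $s$, the term $uY_{\mu_0}$ strictly dominates the other terms of $\delta'u$ for $u\neq0$, and $|\delta'u|\geq\theta|u|$. Let $\phi:I\to B_m$ show that $g\in N_m$. For $u\in I$, Lemma \ref{phibounded} gives
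$$\theta^k|\phi(u)|\leq|\delta'^k\phi(u)|=|\phi(\delta^ku)|=O(\|\delta^ku\|_m)=O(c^k).$$
Hence $\phi=0$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{proofsection}

We first keep the notation and assumptions of \S\ref{xinner}.

\begin{mylem}\label{centralises}
$[\bh,\n]=0$.
\end{mylem}

\begin{proof}
For $Z\in\bh$, the eigenvalues of $\ad Z$ on $K\n$ lie in $K$. By Corollary \ref{twocases}(1) and Lemma \ref{regular}, they are all zero. So $\bh$ acts on $\n$ by nilpotent operators. Also $\n$ acts on $\bg$ by nilpotent operators.

Suppose $[\bh,\n]\neq0$. Choose ideals $\h'\subseteq\bh$ and $\n'\subseteq\n$ of $\bg$ such that $\mathfrak{y}=[\h',\n']\neq0$ and $\dim\h'+\dim\n'$ is minimal. By Engel's theorem, the ideal $\mathfrak{y}$ is properly contained in both $\h'$ and $\n'$. By minimality, $[\h',\mathfrak{y}]=[\mathfrak{y},\n']=0$.

For $Z\in\h'$ and $X\in\n'$, Corollary \ref{twocases}(2) now shows that $[Z,X]$ is nilpotent in $R$. It lies in $\n$, so it is zero by Lemma \ref{regular}. Thus $\mathfrak{y}=0$, a contradiction.
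\end{proof}

\begin{myprop}\label{structure}
We have $\bh=\fs\oplus\fa$, where $\fs$ is a semisimple ideal of $\bg$ generating a finite-dimensional subalgebra of $R$, and $\fa$ is an ideal of $\bg$ contained in the centre of $\n$. If $\g$ is splittable, then $\fa$ is central in $\bg$.
\end{myprop}

\begin{proof}
Let $\fa$ be the radical of $\bh$, a solvable ideal of $\bg$. Then $[\fa,\fa]\subseteq\n$, so $[\fa,[\fa,\fa]]=0$ by Lemma \ref{centralises}. Hence $\fa\subseteq\n$. By the same lemma, $\fa$ is central in both $\bh$ and $\n$. So $\bh=\fs\oplus\fa$ with $\fs=[\bh,\bh]$ semisimple. If $\g$ is splittable, Proposition \ref{ssprop} shows that $\fa$ is central in $\bg$.

Choose a regular semisimple $Z\in\fs$. Its centraliser is a Cartan subalgebra which splits over $K$. By Corollary \ref{twocases}(1), all root vectors of $\fs_K$ have nilpotent image in $R$. Let $I$ be the kernel of $U(\fs_K)\to R$. The radical of $\operatorname{gr}I$ is an $\ad$-stable ideal of the symmetric algebra of $\fs_K$. It contains the root vectors, and hence contains $\fs_K$. So $I$ has finite codimension.
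\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Now let $K$ be arbitrary, and choose a large finite extension $E/K$. By Lemma \ref{fromDr}, $P$ is the preimage of a prime $Q$ of some $D_r$. An ideal of $D_r\otimes_KE$ which is maximal subject to meeting $D_r$ in $Q$ is prime. So $P=A(G)\cap\ker\tau$ for a model $\tau$ of $G$ over $E$.

Proposition \ref{tight} gives an open subgroup $G'$ and a tight model $\tau':D(G',E)\to R'$. Put $P'=A(G')\cap\ker\tau'$. Then $P=\Ind_{G'}^GP'$. The ideal $P'$ is prime, because the $E$-span of $\tau'(G')$ is dense in $R'$. By Proposition \ref{control}, it is controlled by the subgroup $H\leq G'$ attached to $\tau'$.

Finally, $\bar G=\tau'(G')$, and $\tau'(\exp x)=\exp\tau'(x)$ for small $x$. So the Lie algebras of $\bar G$ and $\bar H$ are $\tau'(\g)$ and $\tau'(\h)$. Statements (1)--(3) now follow from Proposition \ref{structure}.
\end{proof}

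\begin{mycor}\label{trivialH}
Suppose that $\g$ is simple and that $G$ has no non-trivial finite normal subgroup. If the prime $P$ of Theorem \ref{main} has infinite codimension, then it is controlled by the trivial subgroup.
\end{mycor}

\begin{proof}
The ideal $\h$ is $0$ or $\g$. If $\h=\g$, then $\bg=\fs$. In that case $R'$ is finite-dimensional, so $P'$ and $P$ have finite codimension. Hence $\h=0$ and $H$ is finite. Being normal in $G'$, it centralises an open subgroup, so it lies in $\ker\Ad$. This kernel is a finite normal subgroup of $G$, so $H=1$. By the formula for $\Ind_{G'}^G$, control by the trivial subgroup passes from $P'$ to $P$.
\end{proof}

\section{The case of a simple Lie algebra}\label{simplesection}

\subsection{Set-up}

In this section $G$ satisfies the hypotheses of Theorem \ref{thm2}, and $\mathcal{Z}$ is the centre of $U$. The hypothesis on $\Ad(G)$ implies that $G$ fixes $\mathcal{Z}$ pointwise and stabilises every ideal $I$ of $U$. So the closed left ideal $D(G)I$ is two-sided.

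We use the following standard facts.

\begin{itemize}
\item If a prime ideal $I$ of $U$ contains an ideal of finite codimension of $\mathcal{Z}$, then $U/I$ has finite length as a bimodule \cite[\S5]{BG}. So there is a smallest ideal $I^+$ strictly containing $I$.

\item Such an $I$ is primitive, since every prime of $U$ is an intersection of primitive ideals. Conversely, a primitive ideal meets $\mathcal{Z}$ in an ideal of finite codimension, by Quillen's lemma. See \cite{Dixmier} for both.

\item A primitive ideal of $U$ has the form $U\cap\Ann L(\chi)$, where $L(\chi)$ is a simple highest-weight module over a finite extension of $K$. This is Duflo's theorem \cite{Duflo}, applied over $\bar K$ to a prime lying over $I$.
\end{itemize}

\subsection{Ideals of affinoid enveloping algebras}

Stanciu \cite{Stanciu} used localisation to show that certain ideals of affinoid enveloping algebras are generated by their intersections with $U$. We can afford to lose a bounded amount of radius, and this allows a short proof for all $p$ and all infinitesimal characters.

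\begin{mylem}\label{algebraic}
There is an integer $c\geq0$ with the following property. Let $m\geq0$, let $\mathcal{J}$ be an ideal of $\Uh_m$ containing an ideal $\mathfrak{z}$ of finite codimension of $\mathcal{Z}$, and put $I=\mathcal{J}\cap U$. Then $\mathcal{J}\cap\Uh_{m+c}$ is contained in the closure $\bar I$ of $I$ in $\Uh_m$.
\end{mylem}

\begin{proof}
After a finite extension of scalars we may assume that $\g_K$ is split, with rank $\ell$ and Weyl group $W$. For a dominant integral weight $\mu$, let $|\mu|$ be the maximum of $\langle\mu+\rho,\alpha^\vee\rangle$ over all roots $\alpha$. Let $U^\mu$ be the $\mu$-isotypic component of $U$ under the adjoint action. Choose an integer $a\geq1$ such that the elements of degree at most $j$ involve only weights with $|\mu|\leq a(j+1)$.

\medskip
\noindent\emph{Claim:} there is an integer $b\geq 0$ with the following property. For $1\leq N\leq M$ there is $z_{N,M}\in\mathcal{Z}$ such that $\ad z_{N,M}$ is the identity on $U^\mu$ for $|\mu|\leq N$, is zero on $U^\mu$ for $N<|\mu|\leq M$, and has norm at most $p^{bM}$ on every $\Uh_m$.

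\noindent\emph{Proof of claim:} use the simple coroots as coordinates on weights. On the grid $\{-M,\dots,M\}^\ell$, interpolate the characteristic function of the $W$-stable set $\{\xi\mid\langle\xi,\alpha^\vee\rangle\leq N\text{ for all }\alpha\}$. Lagrange's formula gives a polynomial of degree at most $2\ell M$ with coefficients in $((2M)!)^{-\ell}\mathbb{Z}$. Its average $f$ over $W$ has the same values at the points $\mu+\rho$ with $|\mu|\leq M$. The Gauss norm of $f$ is $O(p^{2\ell M})$.

Write $f=F(f_1,\dots,f_\ell)$, where the $f_i$ are fixed homogeneous basic invariants. Then $\deg F\leq2\ell M$. The map $(f_1,\dots,f_\ell)$ is finite and surjective, so the preimage of the unit polydisc over $\bar K$ lies in a polydisc of some radius $\theta\geq1$. By the maximum principle, the Gauss norm of $F$ is at most $\theta^{2\ell M}$ times that of $f$.

Let $z_i\in\mathcal{Z}$ correspond to $f_i$ under the Harish-Chandra isomorphism, and put $z_{N,M}=F(z_1,\dots,z_\ell)$. The norms of the operators $\ad z_i$ are bounded independently of $m$, so the claim follows.
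\medskip

Put $c=ab+1$. Let $\pi_N$ be the projection of $U$ onto $U^{(N)}=\bigoplus_{|\mu|\leq N}U^\mu$. Take $u\in\mathcal{J}\cap\Uh_{m+c}$, and write $u=\sum u_j$, collecting the monomials of degree $j$. Then $\|u_j\|_m=O(p^{-cj})$.

If $N\geq a(j+1)$, then $\pi_Nu_j=u_j$. Otherwise $\pi_Nu_j=\ad(z_{N,a(j+1)})u_j$. In either case $\|\pi_Nu_j\|_m=O(p^{-j})$, uniformly in $N$. So $v_N=\sum_j\pi_Nu_j$ converges in $\Uh_m$, and $v_N\to u$ as $N\to\infty$.

Next, $\ad(z_{N,M})u_j=\pi_Nu_j$ when $a(j+1)\leq M$. For the remaining $j$ we have $\|\ad(z_{N,M})u_j\|_m=O(p^{-j})$, uniformly in $M$. Hence $v_N=\lim_M\ad(z_{N,M})u$, and this lies in the closed ideal $\mathcal{J}$.

By Kostant's theorem \cite{Kostant}, $U^{(N)}$ is a finitely generated $\mathcal{Z}$-module. So $U^{(N)}=\Phi+\mathfrak{z}U^{(N)}$ for a finite-dimensional subspace $\Phi$. Therefore $v_N$ lies in the closed subspace $\Phi+\bar I$. As $\bar I\subseteq\mathcal{J}$ and $\Phi\cap\mathcal{J}\subseteq I$, we get $v_N\in\bar I$. Hence $u\in\bar I$.
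\end{proof}

\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}

\begin{myprop}\label{primegenerated}
Let $J$ be a closed prime ideal of infinite codimension in $D(G)$ which contains an ideal of finite codimension of $\mathcal{Z}$. Then $I=J\cap U$ is primitive of infinite codimension, and $J=D(G)I$.
\end{myprop}

\begin{proof}
For ideals $I_1,I_2$ of $U$ we have $D(G)I_1D(G)I_2=D(G)I_1I_2$. So $I$ is prime, and hence primitive. By Lemma \ref{fromDr}, $J$ is the kernel of a model $\tau:D(G)\to R$. If $I$ had finite codimension, then $R_0$ and $R$ would be finite-dimensional, which they are not.

Fix $r$, and let $\sigma:D(G)\to D_r$ be the natural map. Take $m$ so large that \S\ref{affinoid} applies to both $\sigma$ and $\tau$. Let $\mathcal{J}$ be the kernel of $\tau$ on $\Uh_m$, so that $\mathcal{J}\cap U=I$.

By Corollary \ref{trivialH}, $J$ is spanned by the translates of $J\cap D(G_{m+c+2})$. If $\lambda$ lies in this intersection, then $\iota(\lambda)\in\mathcal{J}\cap\Uh_{m+c}$. By Lemma \ref{algebraic}, $\iota(\lambda)$ is a limit in $\Uh_m$ of elements of $I$. Hence $\sigma(\lambda)\in D_rI$. This holds for every $r$, so $J\subseteq\varprojlim D_rI=D(G)I$. The reverse inclusion is clear.
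\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $I$ be a primitive ideal of infinite codimension in $U$. We first show that $D(G)I\cap U=I$.

Write $I=U\cap\Ann L(\chi)$, and let $v$ be a highest-weight vector of $L(\chi)$. For $u\in U$, let $\psi(u)$ be the coefficient of $v$ in $uv$. Since $L(\chi)$ is simple, $I$ is the largest ideal of $U$ killed by $\psi$. On the monomials in a basis adapted to the triangular decomposition, $|\psi|$ grows at most exponentially in the degree. So by \eqref{otherbasis}, $\psi$ extends continuously to $\Uh_m$ for large $m$. The functional $\lambda\mapsto\psi(\iota(1_{G_{m+2}}\cdot\lambda))$ on $D(G)$ extends $\psi$ and kills $D(G)I$. Hence $D(G)I\cap U=I$.

Now let $J$ be any closed ideal with $J\cap U=I$. Since $I^+\not\subseteq J$, there is an $r$ with $I^+\not\subseteq D_rJ$. The preimage of $D_rJ$ in $U$ is then $I$. The ideal $D_rJ$ contains a product of primes which contain it. As $I$ is prime, one of these primes has preimage $I$ in $U$. Its preimage $\tilde J$ in $D(G)$ is a closed prime ideal with $J\subseteq\tilde J$ and $\tilde J\cap U=I$. By Proposition \ref{primegenerated},
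$$D(G)I\subseteq J\subseteq\tilde J=D(G)I.$$
So $D(G)I$ is prime, and it is the only closed ideal meeting $U$ in $I$. Together with Proposition \ref{primegenerated}, this gives the bijection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The $\Qp$-Lie algebra $\g$ is simple, and $\mathbf{G}(F)$ acts on it through the connected group $\operatorname{Res}_{F/\Qp}\mathbf{G}$. A finite normal subgroup of $G$ centralises $\g$, so it is central in $\mathbf{G}^{\mathrm{der}}(F)$ and hence trivial. Thus Theorem \ref{thm2} applies to $G$.

For any ideal $I_1$ of $U$, the subspace $I_1V$ is $\mathbf{G}(F)$-stable, so it is zero or dense. Therefore $I$ is prime. The finitely generated algebra $\mathcal{Z}$ acts by continuous $\mathbf{G}(F)$-endomorphisms of $V$. By Schur's lemma, in the form proved by Dospinescu and Schraen \cite[Theorem 1.1]{DS}, endomorphisms of a topologically irreducible admissible Banach or locally analytic representation are algebraic over $K$. So $I\cap\mathcal{Z}$ has finite codimension in $\mathcal{Z}$, and $I$ is primitive.

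The action of $D(G)$ on $V$ is separately continuous. So $\Ann_{D(G)}V$ is a closed ideal, and it meets $U$ in $I$. Now apply the last statement of Theorem \ref{thm2}.
\end{proof}

\section{Application to prime ideals of Iwasawa algebras}\label{application}

The first lemma is a form of Ardakov's controller theorem \cite{controller}. We include the short proof.

\begin{mylem}\label{generated}
If an ideal $P$ of $KG$ is controlled by $H$, then $P=KG(P\cap KH)$.
\end{mylem}

\begin{proof}
Choose a continuous section $s:G/H\to G$, and define $\kappa:G\to H$ by $x=s(xH)\kappa(x)$. For an open normal subgroup $N\supseteq H$, choose coset representatives $g_i$ in the image of $s$. As $N$ shrinks to $H$, the maps given on $g_iN$ by $x\mapsto g_i^{-1}x$ and by $x\mapsto g_i\kappa(x)$ converge uniformly to $\kappa$ and to the identity respectively.

Left ideals of the compact Noetherian ring $\cO G$ are closed. So for $\lambda\in P\cap\cO G$ we have
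$$\kappa_*\lambda=\lim_N\sum_ig_i^{-1}(1_{g_iN}\cdot\lambda)\in P\cap\cO H.$$
Applying this to each $1_{g_iN}\cdot\lambda$ shows that $\lambda=\lim_N\sum_ig_i\kappa_*(1_{g_iN}\cdot\lambda)$ lies in $\cO G(P\cap\cO H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $G'$, $P'$, $H$ and $\tau'$ from the proof of Theorem \ref{main}. For a $KH$-module $M$, write $M^{\uparrow}=KG\otimes_{KH}M$. This functor is exact, since $\cO G$ is a product of copies of the Noetherian ring $\cO H$. As $P$ is prime, we obtain the following principle.

\medskip
\noindent$(*)$ If $P=\Ann M^\uparrow$ and $M$ has a finite filtration, then $P=\Ann M_1^\uparrow$ for one of the factors $M_1$.
\medskip

Let $\Lambda^\circ=\cO H/(P'\cap\cO H)$ and $\Lambda=\Lambda^\circ[1/p]$. By Lemma \ref{generated}, $KG'/P'=KG'\otimes_{KH}\Lambda$. Hence $P=\Ann\Lambda^\uparrow$.

The group $\bar H$ has an open subgroup $\Sigma\times\Gamma$, where $\Sigma$ has Lie algebra $\fs$ and $\Gamma\cong\Zp^e$ has Lie algebra $\fa$. By Theorem \ref{main}(1), the $\cO$-span $\Phi$ of $\Sigma$ in $\Lambda^\circ$ has finite rank. It is $p$-adically separated, so it is finitely generated. Let $C^\circ$ be the image of $\cO[[\Gamma]]$, and put $C=C^\circ[1/p]$. If the $h_i$ are coset representatives of $\Sigma\times\Gamma$ in $\bar H$, then $\sum h_i\Phi C^\circ$ is compact and dense in $\Lambda^\circ$. So $\Lambda^\circ$ is a finitely generated right module over the commutative Noetherian ring $C^\circ$.

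Consider a non-zero $(KH,C)$-bimodule which is finitely generated over $C$. Let $\mathfrak{c}$ be maximal among the annihilators in $C$ of its non-zero elements. Then $\mathfrak{c}$ is prime, and the elements killed by $\mathfrak{c}$ form a non-zero sub-bimodule which is torsion-free over $C/\mathfrak{c}$. It follows that $\Lambda$ has a finite filtration with factors of this kind. By $(*)$, $P=\Ann M^\uparrow$ for one such factor $M$, with associated prime $\mathfrak{c}$.

By Cohen's structure theorem, $C^\circ/(\mathfrak{c}\cap C^\circ)$ is finite over a power series ring $\cO[[T_1,\dots,T_k]]$. Extend the Gauss norm with $|T_i|=|p|$ to its field of fractions, and let $L$ be the completion. Then $L$ is discretely valued, and $C^\circ\to L$ is continuous.

Put $V=M\otimes_CL$. This is finite-dimensional over $L$. The action of $\cO H$ on it is continuous, since $M$ is spanned by a compact subquotient of the bimodule $\Lambda^\circ$. As a $KH$-module, $V$ contains $M$ and is a quotient of a direct sum of copies of $M$. So $P=\Ann V^\uparrow$. After a finite extension of $L$, the composition factors of $V$ are absolutely irreducible, and by $(*)$ we may replace $V$ by one of them. This proves the first statement.

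If $G$ is uniform, then $H^+=\{g\in G\mid\log g\in\h\}$ is a closed normal subgroup \cite[Proposition 4.31]{DDMS}. It contains $H$ with finite index. We can then replace $(H,V)$ by $H^+$ and a suitable composition factor of $KH^+\otimes_{KH}V$, again extending $L$ finitely.

Finally, suppose that $\g$ is splittable and that $P$ is the annihilator of a simple module $\Theta$. Choose an open normal subgroup $N$ of $G$, contained in $G'$, such that $\tau'(N)\subseteq R'_0$. Then $\tau'(N)$ spans a dense subspace of the prime ring $R'_0$, so $\mathfrak{p}=P'\cap KN$ is prime. Also $P\cap KN=\bigcap_{g\in G}{}^g\mathfrak{p}$, so $\mathfrak{p}$ is a minimal prime over $P\cap KN$. By Clifford's theorem, $\Theta$ is a finite direct sum of simple $KN$-modules. Hence $\mathfrak{p}$ is the annihilator of one of them.

By Theorem \ref{main}(3), we may shrink $\Gamma$ so that it is central in $\tau'(N)$. Its elements then act as endomorphisms of this simple module. They are algebraic over $K$, by \cite[Theorem 1.1]{DS} and the duality \cite[Theorem 3.5]{ST1}. Thus $C$ is finite-dimensional, and $L$ is finite over $K$.
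\end{proof}

We end by recording what the general theory says in the two extreme cases discussed in the introduction. Recall that $P$ is \emph{faithful} if $G$ embeds in $(KG/P)^\times$.

\begin{mycor}\label{special}
\begin{enumerate}
\item If $\g$ is simple and $G$ has no non-trivial finite normal subgroup, then every non-zero ideal of $KG$ has finite codimension. In particular, Question B of \cite{AW2} has a positive answer for simple $\g$ when $K$ is finite over $\Qp$.
\item Suppose that $G$ is $p$-valuable, and that $\g$ is splittable and has no non-zero semisimple ideal. Then every faithful prime of $KG$ is generated by its intersection with $KZ(G)$. For nilpotent $G$, this is the characteristic zero case of \cite[Conjecture A]{JW}.
\end{enumerate}
\end{mycor}

\begin{proof}
(1) By Corollary \ref{trivialH} and Lemma \ref{generated}, a prime of infinite codimension is zero. Since $KG$ is Noetherian, a non-zero ideal contains a product of non-zero primes, and so has finite codimension. If an affinoid highest-weight module with generator $v$ is not faithful, then its dense subspace $KGv$ is therefore finite-dimensional, and so is the module.

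(2) Here $\Ad(g)=\exp(\ad\log g)$ for all $g\in G$, so every ideal of $\g$ is $G$-stable. Let $\mathfrak{k}$ be the kernel of $\g\to\bg$. For large $m$, the subgroup $\exp(\mathfrak{k}\cap p^m\mathcal{L})$ is normal in $G$. It acts trivially modulo $P'$, and hence modulo $P$. So $\mathfrak{k}=0$. By Theorem \ref{main}, $\h=\fa$ is central, and thus $H\leq Z(G)$. Therefore $P=\Ann\Lambda^\uparrow=KG(P'\cap KH)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{controller} K. Ardakov, The controller subgroup of one-sided ideals in completed group rings, Contemp. Math. 562 (2012).

\bibitem{AB} K. Ardakov and K. A. Brown, Ring-theoretic properties of Iwasawa algebras: a survey, Doc. Math., Extra Volume Coates (2006), 7--33.

\bibitem{AW1} K. Ardakov and S. Wadsley, On irreducible representations of compact $p$-adic analytic groups, Ann. of Math. 178 (2013), 453--557.

\bibitem{AW2} K. Ardakov and S. Wadsley, Verma modules for Iwasawa algebras are faithful, M\"unster J. Math. 7 (2014), 5--26.

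\bibitem{BG} J. Bernstein and S. Gelfand, Tensor products of finite and infinite dimensional representations of semisimple Lie algebras, Compositio Math. 41 (1980), 245--285.

\bibitem{Dixmier} J. Dixmier, Enveloping Algebras, North-Holland, 1977.

\bibitem{DDMS} J. D. Dixon, M. du Sautoy, A. Mann and D. Segal, Analytic Pro-$p$ Groups, 2nd edition, Cambridge University Press, 1999.

\bibitem{DS} G. Dospinescu and B. Schraen, Endomorphism algebras of admissible $p$-adic representations of $p$-adic Lie groups, Represent. Theory 17 (2013), 237--246.

\bibitem{Duflo} M. Duflo, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, Ann. of Math. 105 (1977), 107--120.

\bibitem{FM} J. W. Fisher and S. Montgomery, Semiprime skew group rings, J. Algebra 52 (1978), 241--247.

\bibitem{Jones} A. Jones, Primitive ideals in rational, nilpotent Iwasawa algebras, Adv. Math. 403 (2022).

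\bibitem{JW} A. Jones and W. Woods, New directions in the study of prime ideals in rational, nilpotent Iwasawa algebras, arXiv:2603.26626, 2026.

\bibitem{Kohlhaase} J. Kohlhaase, Invariant distributions on $p$-adic analytic groups, Duke Math. J. 137 (2007), 19--62.

\bibitem{Kostant} B. Kostant, Lie group representations on polynomial rings, Amer. J. Math. 85 (1963), 327--404.

\bibitem{LP} M. Lorenz and D. S. Passman, Prime ideals in crossed products of finite groups, Israel J. Math. 33 (1979), 89--132.

\bibitem{Mann1} S. Mann, Faithfulness of generalised Verma modules for Iwasawa algebras, arXiv:2202.08170, 2022.

\bibitem{Mann2} S. Mann, Faithfulness of highest-weight modules for Iwasawa algebras in type D, arXiv:2410.20246, 2024.

\bibitem{Roseblade} J. E. Roseblade, Prime ideals in group rings of polycyclic groups, Proc. London Math. Soc. 36 (1978), 385--447.

\bibitem{ST1} P. Schneider and J. Teitelbaum, Banach space representations and Iwasawa theory, Israel J. Math. 127 (2002), 359--380.

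\bibitem{ST2} P. Schneider and J. Teitelbaum, Algebras of $p$-adic distributions and admissible representations, Invent. Math. 153 (2003), 145--196.

\bibitem{Stanciu} I. Stanciu, Primitive ideals in the affinoid enveloping algebras of semisimple Lie algebras, arXiv:2103.16906, 2021.

\end{thebibliography}
\end{document}
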